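\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hh}{\hat h}

\title{Uniform boundedness of periodic orbits via Vojta's conjecture}
\author{Claude}
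\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Vojta's conjecture for rational points over $\bbQ$ implies the uniform boundedness conjecture of Morton and Silverman in full: in every dimension, in every degree, and over all number fields of bounded degree. Earlier conditional results treated polynomials in one variable and abelian varieties. Over a fixed number field, we also deduce from Vojta's conjecture the dynamical Lang conjecture in every dimension and the Lang--Silverman conjecture. The proof resolves the degenerations of a high iterate on a high fiber power of a family of maps. It then bounds the heights of cross-ratios of preperiodic points in terms of the canonical divisor of the resulting variety.
\end{abstract}

\maketitle

\section{Introduction}

For $d\ge2$, denote by $\Rat_d$ the variety of degree $d$ rational maps of $\bbP^1$. To a tuple of periods $\bfm=(m_1,\ldots,m_{2d-2})$ one associates the variety $X_d^\bfm$, whose general point is a map together with $2d-2$ periodic points of these periods lying on distinct orbits~\cite{Gor15}. By studying maps close to the boundary of $\Rat_d$, Gorbovickis~\cite{Gor26} proved that the multipliers of the marked orbits are algebraically independent unless all $d+1$ fixed points are marked. Over $\bbC$, therefore, periods and multipliers can be prescribed almost freely.

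The varieties $X_d^\bfm$ are defined over $\bbQ$, and the basic arithmetic question about them is how much of this freedom survives over number fields. The expected answer is that a long periodic orbit cannot be marked over a number field of small degree, whatever its multiplier may be. This is part of the following conjecture; see~\cite{Survey} for its history and~\cite{DS} for its formulation in terms of spaces of marked orbits.

\begin{conjecture}[Morton--Silverman~\cite{MS}]\label{conj_MS}
For all $N\ge1$, $d\ge2$ and $D\ge1$ there is a number $B(N,d,D)$ such that every degree $d$ morphism $f\colon\bbP^N\to\bbP^N$, defined over a number field $K$ with $[K:\bbQ]\le D$, has at most $B(N,d,D)$ preperiodic points in $\bbP^N(K)$.
\end{conjecture}

Conjecture~\ref{conj_MS} is open already for $(N,d,D)=(1,2,1)$. It implies Merel's theorem on torsion of elliptic curves~\cite{Merel} and, by a result of Fakhruddin~\cite[Corollary~2.4]{Fak}, the uniform boundedness of torsion on abelian varieties of any given dimension.

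In this paper we derive it from a standard conjecture of Diophantine geometry that makes no reference to dynamics. We write $h$ for the absolute logarithmic Weil height, $h_G$ for a Weil height attached to a divisor $G$, and $K_Z$ for a canonical divisor of a smooth variety $Z$. The following statement is Vojta's Main Conjecture in the case of an empty boundary divisor.

\begin{conjecture}[Vojta~{\cite[Conjecture~3.4.3]{Vojta}}]\label{conj_Vojta}
Let $Z$ be a smooth projective variety over a number field $K$, let $A$ be an ample divisor on $Z$, and let $\varepsilon>0$. Then
\[
h_{K_Z}(P)\le\varepsilon h_A(P)+O(1)
\]
for all $P\in Z(K)$ outside a proper Zariski closed subset of $Z$.
\end{conjecture}

\begin{theorem}\label{main_theorem}
If Conjecture~\ref{conj_Vojta} holds for $K=\bbQ$, then Conjecture~\ref{conj_MS} holds for all $N$, $d$ and $D$.
\end{theorem}

We stress that this is an implication: Conjecture~\ref{conj_MS} itself is not proved here. The hypothesis is used only once, in inequality~\eqref{vojta_eq}, and our constants are not effective.

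The closest earlier result is due to Looper, who first treated unicritical polynomials~\cite{Looper1} and then obtained the following.

\begin{theorem}[\cite{Looper2}]\label{old_theorem}
Assume the $abcd$ conjecture, a version of the $abc$ conjecture for sums of more than three terms. Then the number of preperiodic points in a number field $K$ of a polynomial $f\in K[z]$ of degree $d\ge2$ is bounded in terms of $K$ and $d$.
\end{theorem}

The $abcd$ conjecture and Conjecture~\ref{conj_Vojta} are different special cases of Vojta's general conjectures. The conclusion of Theorem~\ref{main_theorem} goes beyond that of Theorem~\ref{old_theorem} in three ways: it covers all rational maps of $\bbP^1$, it holds in every dimension, and the bound depends on $K$ only through its degree.

Unconditionally, R.~Zhang~\cite{Zhang} has recently bounded the periodic points of unicritical polynomials of degree at least $4$. For abelian varieties over number fields, Abramovich and V\'arilly-Alvarado~\cite{AVA} used Vojta's conjecture to bound full level structures. Gao and Gu~\cite{GG} deduced bounds for torsion and small points from a higher-dimensional Szpiro conjecture, as Hindry and Silverman~\cite{HS88} had done for elliptic curves. For unconditional results over function fields, see Doyle--Poonen~\cite{DP}, Ji--Xie~\cite{JX} and Looper--Yap~\cite{LY}.

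Theorem~\ref{main_theorem} comes from a more precise statement about points of small canonical height. Preperiodic points may lie on invariant subvarieties, so we have to allow varieties other than $\bbP^N$.

\begin{definition}\label{system_def}
Let $N,\delta\ge1$ and $d\ge2$. A \emph{system of type $(N,d,\delta)$} over a field of characteristic zero is a pair $(X,f)$ such that
\begin{enumerate}[(i)]
\item $X\subset\bbP^N$ is a normal, geometrically integral variety of positive dimension, cut out as a scheme by forms of degree $\delta$;
\item the restriction map $H^0(\bbP^N,\cO(1))\to H^0(X,\cO(1))$ is bijective;
\item $f\colon X\to X$ is given by $N+1$ forms of degree $d$ with no common zero on $X$.
\end{enumerate}
A \emph{presentation} $p$ of $(X,f)$ is the vector of coefficients of $\binom{N+\delta}{\delta}$ forms $\psi_\beta$ of degree $\delta$ that cut out $X$ (some may be zero) and of forms $\varphi_0,\ldots,\varphi_N$ as in (iii).
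\end{definition}

Such a map $f$ is finite and surjective. Over a number field $K$, we write $h(p)$ for the height of the projective point $(1:p)$ and put
\[
H(X,f):=1+\min h(p),
\]
where $p$ runs over the presentations over $K$ of all $\GL_{N+1}(K)$-conjugates of $(X,f)$. The minimum exists by Northcott's theorem. The canonical height~\cite{CS}
\[
\hh_f(x):=\lim_{m\to\infty}d^{-m}h(f^m(x))
\]
is invariant under conjugation, satisfies $\hh_f\circ f=d\,\hh_f$, and vanishes at preperiodic points.

\begin{theorem}\label{small_theorem}
Assume Conjecture~\ref{conj_Vojta} for a number field $K$. For every type $(N,d,\delta)$ there are $\varepsilon>0$ and $\ell\ge1$ such that, for every system $(X,f)$ of this type over $K$, the set
\[
\{x\in X(K):\ \hh_f(x)\le\varepsilon H(X,f)\}
\]
lies in a hypersurface of degree at most $\ell$ that does not contain $X$.
\end{theorem}

The main new ingredient is a lower bound for the height of the canonical divisor on a fiber power of a degenerating family. We take the $k$-th fiber power and blow it up so that a high iterate of $f$ becomes a morphism on each factor, also over the degenerate parameters. A vanishing theorem then produces adjoint forms at a cost that does not depend on $k$. A determinant inequality converts these forms into a bound for the \emph{sum} of the heights of $k$ cross-ratios. Given Conjecture~\ref{conj_Vojta}, the cross-ratios must therefore have negligible height. Since they determine the system up to conjugacy, this contradicts the minimality in the definition of $H(X,f)$.

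Several ideas are borrowed. Fiber powers were used to obtain uniform bounds from Lang's conjecture by Caporaso, Harris and Mazur~\cite{CHM}. Lemma~\ref{adjoint_lemma} is a version of the fiber product trick of Viehweg~\cite{Viehweg}, combined with Koll\'ar's method of deducing global generation from vanishing~\cite{Kollar}. Cross-ratios of preperiodic points are central in~\cite{Looper2}. Heights on ultrapowers belong to the theory of globally valued fields~\cite{GVF}, and our final descent is in the spirit of Chatzidakis and Hrushovski~\cite{CH}.

Theorem~\ref{small_theorem} also gives lower bounds for canonical heights.

\begin{corollary}\label{cor_Lang}
Assume Conjecture~\ref{conj_Vojta} for a number field $K$.
\begin{enumerate}[(a)]
\item For every type $(N,d,\delta)$ there is $c>0$ such that $\hh_f(x)\ge c\,H(X,f)$ for every system $(X,f)$ of this type over $K$ and every $x\in X(K)$ with Zariski dense orbit.
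\item For every $g\ge1$ there is $c>0$ such that $\hh(x)\ge c\max\{1,h_{\mathrm{Fal}}(A)\}$ for every principally polarized abelian variety $A$ of dimension $g$ over $K$ and every $x\in A(K)$ with $\bbZ x$ Zariski dense. Here $\hh$ is the N\'eron--Tate height and $h_{\mathrm{Fal}}$ is the stable Faltings height.
\end{enumerate}
\end{corollary}

Up to a constant factor, $H(\bbP^N,f)$ dominates both the height of $f$ in the moduli space and the logarithmic norm of its minimal resultant. Thus (a) contains the dynamical Lang conjecture; see~\cite[Conjecture~4.98]{ADS} and~\cite{Survey}. Part (b) is the Lang--Silverman conjecture~\cite{Sil84}, in its form for the stable height.

\section{Strategy of the proof of Theorem~\ref{main_theorem}}\label{sec:strategy}

\subsection{Degenerating sequences and their cross-ratios}

We argue by contradiction, and an ultrafilter lets us treat a sequence of counterexamples as a single system. Fix a number field $K$ and a nonprincipal ultrafilter on the positive integers. ``Almost all $j$'' refers to this ultrafilter. Let $\bK$ be the field of sequences in $K$ modulo equality for almost all $j$. The constant sequences form a copy of $K$, which is algebraically closed in $\bK$.

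A constructible condition defined over $K$ holds for a vector with entries in $\bK$ if and only if it holds for almost all terms of a representing sequence. We call this principle \emph{transfer}. It applies, for example, to being a presentation of a system, to conjugacy by a given matrix, to finiteness of a morphism, and to invariance of a closed subset; see~\cite[\S9]{EGA}. In particular, a sequence of systems $(X_j,f_j)$ of one type over $K$ defines a system $(X,f)$ over $\bK$, and conversely.

A projective variety $V$ over $\bK$ is represented by a sequence of varieties $V_j$ over $K$. Given subsets $\Sigma_j\subset V_j(K)$, the points $(x_j)\in V(\bK)$ with $x_j\in\Sigma_j$ for almost all $j$ form a subset $\Sigma\subset V(\bK)$. Such subsets are called \emph{internal}. If $V$ is geometrically integral and defined over a subfield $E\subset\bK$, we say that a point of $V(\bK)$ is \emph{generic over $E$} if it lies in no proper closed subset defined over $E$.

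\begin{lemma}\label{generic_lemma}
If $E$ is countable and $\Sigma\subset V(\bK)$ is internal and Zariski dense, then the points of $\Sigma$ that are generic over $E$ are Zariski dense in $V$.
\end{lemma}

\begin{proof}
Enumerate the proper closed subsets defined over $E$ as $V^1,V^2,\ldots$. For each $\ell$, the set $\Sigma_j$ is not contained in $V^1_j\cup\dots\cup V^\ell_j$ for almost all $j$. For each $j$, choose $x_j\in\Sigma_j$ outside this union, with $\ell\le j$ as large as possible. Then $(x_j)$ is generic over $E$. To make it avoid a given proper closed subset over $\bK$, first adjoin to $E$ the coefficients of equations of that subset.
\end{proof}

The height of a point over $\bK$ is a sequence of real numbers, and inequalities between sequences are understood to hold for almost all $j$. Given a sequence $H\ge1$, we write $u=O(H)$ if $|u|\le CH$ for some real $C$, and $u=o(H)$ if $|u|\le\varepsilon H$ for every real $\varepsilon>0$. The elements of $\bK$ of height $O(H)$ form a field containing $K$. If $H\to\infty$ along the ultrafilter, then so does the set
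\[
\bK_0:=\{x\in\bK:\ h(x)=o(H)\}.
\]

Consider now systems $(X_j,f_j)$ of one type over $K$, with presentations $p_j$. Put
\[
p=(p_j),\qquad H=1+h(p),\qquad F=K(p)\subset\bK .
\]
The system $(X,f)$ is defined over the finitely generated field $F$, and every element of $F$ has height $O(H)$.

\begin{lemma}\label{height_lemma}
There is a real number $C_0$ such that, for almost all $j$, we have $|\hh_{f_j}-h|\le C_0H_j$ on $X_j(K)$.
\end{lemma}

\begin{proof}
The bound $h(f_j(x))\le d\,h(x)+O(H)$ is immediate. The forms $\varphi_\alpha,\psi_\beta$ have no common zero. By the Nullstellensatz, a power of each coordinate is a combination of them whose coefficients are forms over $F$. These identities hold for almost all $j$, and their coefficients have height $O(H)$. They give $d\,h(x)\le h(f_j(x))+O(H)$, uniformly in $x\in X_j(K)$. Summing the telescoping series for $\hh_{f_j}$ proves the lemma.
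\end{proof}

\begin{definition}
A \emph{degenerating sequence} consists of systems $(X_j,f_j)$ and presentations $p_j$ as above, together with subsets $\Sigma_j\subset X_j(K)$, such that
\begin{enumerate}[(i)]
\item $H\to\infty$ along the ultrafilter;
\item $\sup_{x\in\Sigma_j}\hh_{f_j}(x)=o(H)$;
\item the internal set $\Sigma$ is Zariski dense in $X$.
\end{enumerate}
\end{definition}

We put $\Sigma^+=\Sigma\cup f(\Sigma)$. This set is internal and dense, and its points have canonical height $o(H)$.

Next we define cross-ratios on $X$. Let $n=\dim X$, and let $\widetilde X\to X$ be a resolution of singularities over $F$ that is an isomorphism over the smooth locus. Let $L$ be the pullback of $\cO(1)$ to $\widetilde X$. For $a\ge n+1$, consider the space of adjoint forms
\[
W_a:=H^0(\widetilde X,K_{\widetilde X}+aL).
\]
It is nonzero; see the proof of Lemma~\ref{polarization_lemma}. Choose a basis $w_1,\ldots,w_r$ of $W_a$ over $F$, and put
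\[
u:=(1,w_2/w_1,\ldots,w_r/w_1)\in F(X)^r,\qquad [z_1,\ldots,z_r]:=\det\bigl(u(z_1),\ldots,u(z_r)\bigr).
\]
This determinant is a nonzero rational function on $X^r$. If $r\ge2$, the \emph{cross-ratio} is the rational function on $X^{r+2}$ given by
\begin{equation}\label{rho_eq}
\rho_a(z_1,\ldots,z_{r+2}):=\frac{[z_1,z_2,S]\,[z_3,z_4,S]}{[z_1,z_3,S]\,[z_2,z_4,S]},\qquad S=(z_5,\ldots,z_{r+2}).
\end{equation}
It does not depend on the basis or on the scaling of the vectors $u(z_i)$. For $X=\bbP^1$ and $a=3$, it is the classical cross-ratio of four points.

The proof rests on two propositions. The point of the first one is that its constant is independent of $k$.

\begin{proposition}\label{prop_cross_ratio}
Assume Conjecture~\ref{conj_Vojta} for $K$. Consider a degenerating sequence and an integer $a\ge n+1$ with $r=\dim W_a\ge2$. There is a real number $C$ such that
\[
h(\rho_a(\bfz_1))+\dots+h(\rho_a(\bfz_k))\le CH
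\]
for every $k\ge1$ and all $\bfz_1,\ldots,\bfz_k\in(\Sigma^+)^{r+2}$ such that $(\bfz_1,\ldots,\bfz_k)\in X^{k(r+2)}$ is generic over $F$.
\end{proposition}

\begin{proposition}\label{prop_descent}
Suppose that a degenerating sequence satisfies the conclusion of Proposition~\ref{prop_cross_ratio} for each $a\in\{n+1,n+2\}$ with $\dim W_a\ge2$. Then some $\GL_{N+1}(\bK)$-conjugate of $(X,f)$ has a presentation with entries in $\bK_0$.
\end{proposition}

They are proved in Sections~\ref{sec:fiber} and~\ref{sec:descent}. We first deduce from them the results of the introduction.

\subsection{Proof of the main results modulo Propositions~\ref{prop_cross_ratio} and~\ref{prop_descent}}

\begin{proof}[Proof of Theorem~\ref{small_theorem}]
Suppose that the theorem fails for some type. Then for each $j$ there is a system $(X_j,f_j)$ of this type for which the set
\[
\Sigma_j=\{x\in X_j(K):\ \hh_{f_j}(x)\le H(X_j,f_j)/j\}
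\]
lies in no hypersurface of degree at most $j$ that does not contain $X_j$. After conjugating, we may choose presentations with $H_j=1+h(p_j)=H(X_j,f_j)$.

A form that vanishes on $\Sigma$ but not on $X$ would give such a hypersurface for almost all $j$. Hence $\Sigma$ is Zariski dense. If $H$ were bounded, then Lemma~\ref{height_lemma} and Northcott's theorem would put almost all $\Sigma_j$ inside one finite set, and $\Sigma$ would be finite. So $H\to\infty$, and we have a degenerating sequence.

By Propositions~\ref{prop_cross_ratio} and~\ref{prop_descent}, a conjugate of $(X,f)$ has a presentation $p'$ with $h(p')=o(H)$. By transfer, $p'_j$ presents a conjugate of $(X_j,f_j)$ for almost all $j$. Therefore $H\le1+h(p')=o(H)$, which is absurd.
\end{proof}

Hypersurfaces of bounded degree over $K$ define a hypersurface over $\bK$. So Theorem~\ref{small_theorem} has the following consequence for any sequence of systems of one type:
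\begin{equation}\label{not_dense_eq}
\text{if }\ \sup_{x\in\Sigma_j}\hh_{f_j}(x)=o\bigl(H(X_j,f_j)\bigr),\ \text{ then $\Sigma$ is not Zariski dense in $X$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main_theorem}]
Take $K=\bbQ$. We first show that the number of rational preperiodic points is bounded among systems of any fixed type. Otherwise, there are systems $(X_j,f_j)$ of one type whose sets $\Sigma_j$ of rational preperiodic points have at least $j$ elements. Then $\Sigma\subset X(\bK)$ is infinite and $f(\Sigma)\subset\Sigma$.

Let $V$ be the Zariski closure of $\Sigma$. Since $f$ is finite and $f(V)\subset V$, the map $f$ sends each component of $V$ of maximal dimension onto such a component. Hence one of them, say $X'$, satisfies $f^q(X')=X'$ for some $q\ge1$. It has positive dimension, and $\Sigma\cap X'$ is dense in it. Having a smooth $\bK$-point, $X'$ is geometrically integral.

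Let $\nu\colon X''\to X'$ be the normalization, and let $f''$ be the lift of $f^q$ to $X''$. The line bundle $L''=\nu^*\cO(1)$ is ample, and its pullback under $f''$ is its $d^q$-th power. The complete linear system of a high power of $L''$ embeds $X''$ as a projectively normal variety. This makes $(X'',f'')$ a system over $\bK$, of some type. By transfer, it comes from systems $(X_j'',f_j'')$ of that type, and $\nu$ comes from finite morphisms
\[
\nu_j\colon X_j''\to X_j,\qquad \nu_j\circ f_j''=f_j^q\circ\nu_j .
\]
As $\nu_j$ is finite, the rational points in $\nu_j^{-1}(\Sigma_j)$ are preperiodic for $f_j''$. The internal set that they define is dense in $X''$, because $\nu$ is an isomorphism over a dense open subset of $X'$. This contradicts~\eqref{not_dense_eq}.

We pass to number fields by restriction of scalars, as in~\cite{Fak}. Let $f$ be a degree $d$ endomorphism of $\bbP^N$ over a number field $E$ of degree $D$. Consider the product of $D$ copies of $\bbP^N$, indexed by the embeddings $\sigma\colon E\to\overline\bbQ$. The Galois group acts on it by conjugating coordinates and permuting the factors. This action commutes with $\prod_\sigma f^\sigma$ and extends semilinearly to the tensor space of the Segre embedding. By Galois descent, we obtain a variety $X\subset\bbP^{(N+1)^D-1}$ and an endomorphism of $X$, both defined over $\bbQ$. Moreover, $X(\bbQ)$ is identified with $\bbP^N(E)$ compatibly with the dynamics.

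The Segre variety is smooth, projectively normal and cut out by quadrics, and our endomorphism pulls $\cO(1)$ back to $\cO(d)$. We have thus obtained a system of type $((N+1)^D-1,d,2)$ over $\bbQ$, and the first part of the proof applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_Lang}]
If (a) fails, then there are systems $(X_j,f_j)$ of one type and points $x_j\in X_j(K)$ with dense orbits such that $\hh_{f_j}(x_j)<H(X_j,f_j)/j^2$. Apply~\eqref{not_dense_eq} to the sets $\Sigma_j=\{f_j^i(x_j):d^i\le j\}$. The set $\Sigma$ contains the orbit of $x=(x_j)$, so the closure $V$ of this orbit is a proper closed subset of $X$. We have $x\in V$ and $f(V)\subset V$. By transfer, for almost all $j$ the orbit of $x_j$ lies in the proper closed subset $V_j$, a contradiction.

For (b), pull back the Poincar\'e bundle along the graph of the polarization and take its square. This is a symmetric line bundle over $K$ whose class is four times the polarization. It embeds $A$ as a projectively normal variety cut out by quadrics~\cite[Chapter~7]{BL}. The doubling map $f$ then gives a system of type $(4^g-1,4,2)$, for which $\hh_f$ is a fixed multiple of $\hh$.

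An irreducible subvariety of $A$ that is mapped onto itself by multiplication by an integer greater than $1$ is a torsion translate of an abelian subvariety~\cite{Hindry}. Apply this to a periodic component of the closure of the $f$-orbit of $x$. Since $\bbZ x$ is dense, that component is $A$. Hence (a) applies to $x$.

Finally, the point of the Siegel moduli space that represents $A$ is a piecewise rational function of a presentation, so its height is $O(H(A,f))$. By Faltings's comparison of heights~\cite{Faltings}, $h_{\mathrm{Fal}}(A)$ is bounded above by a multiple of $H(A,f)$ as well.
\end{proof}

\section{Adjoint forms on fiber powers}\label{sec:fiber}

In this section we prove Proposition~\ref{prop_cross_ratio}. We keep the notation $F$, $\widetilde X$, $L$, $W_a$, $r$ and $u$ of Section~\ref{sec:strategy}, with $a$ fixed. Let $Y$ be a smooth projective variety over $K$ with function field $F$.

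If $Z$ is a projective model over $K$ of the function field $F(X^k)$, then there are natural rational maps
\[
\pi\colon Z\dashrightarrow Y,\qquad q_1,\ldots,q_k\colon Z\dashrightarrow\bbP^N .
\]
The map $\pi$ comes from the inclusion $F\subset F(X^k)$, and $q_i$ comes from the $i$-th projection $X^k\to X\subset\bbP^N$. Given $m\ge1$, we let $g_i\colon Z\dashrightarrow\bbP^N$ be the map obtained from the $i$-th projection followed by $f^m$.

\begin{lemma}[Adjoint forms on fiber powers]\label{adjoint_lemma}
There is a divisor $\Gamma$ on $Y$ with the following property. For all $k,m\ge1$, there exist a smooth projective model $Z$ of $F(X^k)$, on which $\pi$ and all the $g_i$ are morphisms, and a divisor $G$ on $Z$ such that:
\begin{enumerate}[(i)]
\item the class
\[
K_Z+\frac{a}{d^m}\sum_{i=1}^kg_i^*\cO(1)+\pi^*\Gamma-G
\]
is $\bbQ$-linearly equivalent to an effective $\bbQ$-divisor;
\item there are sections $t_1,\ldots,t_{r^k}\in H^0(Z,G)$ and a matrix $T\in\GL_{r^k}(F)$ such that the rational map $(t_1:\dots:t_{r^k})$ is given on $X^k$ by
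\[
(z_1,\ldots,z_k)\longmapsto T\bigl(u(z_1)\otimes\dots\otimes u(z_k)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a dense open set $U\subset Y$ on which the entries of $p$ are regular. Let $\mathcal X\subset U\times\bbP^N$ be the closed subscheme defined by the forms $\psi_\beta$. After shrinking $U$, we may assume that the forms $\varphi_\alpha$ have no common zero on $\mathcal X$ and map $\mathcal X$ to itself. Let $\Delta$ be an effective divisor on $Y$ whose support contains $Y\setminus U$. Let $A$ be a very ample divisor on $Y$, and put
\[
e=\dim Y,\qquad \Gamma=\Delta+(e+1)A .
\]
None of these choices involves $k$ or $m$.

By Hironaka's theorem, we can choose a smooth projective model $Z$ on which $\pi$, $q_i$ and $g_i$ are morphisms. We can also arrange that the generic fiber $Z_F$ of $\pi$ has a birational morphism to $\widetilde X^k$, and that $\pi^*\Delta$ has simple normal crossing support. Put $L_i=q_i^*\cO(1)$ and $M_i=g_i^*\cO(1)$.

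The morphism $(\pi,q_i)$ maps $\pi^{-1}(U)$ into $\mathcal X$, where the forms of degree $d^m$ that define $f^m$ have no common zero. Hence $M_i$ and $d^mL_i$ are isomorphic over $\pi^{-1}(U)$. That is,
\[
M_i\sim d^mL_i+E_i
\]
for some divisor $E_i$ supported on $\pi^{-1}(\Delta)$. Define
\[
E=\frac a{d^m}\sum_iE_i,\qquad M=\frac a{d^m}\sum_iM_i,\qquad R=a\sum_iL_i+\lceil E\rceil,\qquad B=\lceil E\rceil-E .
\]
Then $R$ is an integral divisor and $R\sim_{\bbQ}M+B$. The coefficients of $B$ lie in $[0,1)$, and its support is contained in that of $\pi^*\Delta$. In particular,
\begin{equation}\label{rounding_eq}
B\le\pi^*\Delta .
\end{equation}
Set $G=K_Z+R+(e+1)\pi^*A$. The class in (i) is that of $\pi^*\Delta-B$, so (i) follows from~\eqref{rounding_eq}.

Since $f^m$ is finite, the morphism $(\pi,g_1,\ldots,g_k)\colon Z\to Y\times(\bbP^N)^k$ is generically finite onto its image. For every integer $s\ge1$, the $\bbQ$-divisor $M+s\pi^*A$ is the pullback of an ample $\bbQ$-divisor under this morphism, so it is nef and big. The Kawamata--Viehweg theorem~\cite[Theorem~9.1.18]{Laz} says that $K_Z+R'$ has no higher cohomology if $R'$ is an integral divisor numerically equivalent to the sum of a nef and big $\bbQ$-divisor and a simple normal crossing divisor with coefficients in $[0,1)$. Thus
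\[
H^i(Z,K_Z+R+s\pi^*A)=0\qquad(i>0,\ s\ge1).
\]
Taking $s$ large shows that the higher direct images of $\cO_Z(K_Z+R)$ under $\pi$ vanish~\cite[Lemma~4.3.10]{Laz}. By the Leray spectral sequence, the sheaf $\mathcal W=\pi_*\cO_Z(K_Z+R)$ satisfies
\[
H^i(Y,\mathcal W(sA))=0\qquad(i>0,\ s\ge1).
\]
Therefore $\pi_*\cO_Z(G)=\mathcal W((e+1)A)$ is $0$-regular in the sense of Castelnuovo and Mumford, and so it is globally generated~\cite[Theorem~1.8.5]{Laz}.

The divisors $\lceil E\rceil$ and $\pi^*A$ do not meet $Z_F$. By birational invariance of adjoint forms and the K\"unneth formula, the generic fiber of $\pi_*\cO_Z(G)$ is
\[
H^0\Bigl(Z_F,K_{Z_F}+a\sum_iL_i\Bigr)=H^0\Bigl(\widetilde X^k,K_{\widetilde X^k}+a\sum_i\mathrm{pr}_i^*L\Bigr)=W_a^{\otimes k}.
\]
Choose global sections $t_1,\ldots,t_{r^k}$ that form an $F$-basis of this space. Let $T$ be the matrix that expresses them in the basis $w_{i_1}\otimes\dots\otimes w_{i_k}$. Dividing by $w_1\otimes\dots\otimes w_1$ gives (ii).
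\end{proof}

We have no control over the matrix $T$, and it need not be a tensor product. The next lemma shows that this does not matter. For a tuple $\mathbf v$ of $r+2$ vectors in $K^r$, any $r$ of which are linearly independent, we define $\rho(\mathbf v)\in K$ by the determinant formula~\eqref{rho_eq}.

\begin{lemma}[Cross-ratios and tensor products]\label{tensor_lemma}
Let $r\ge2$, let $\mathbf v_1,\ldots,\mathbf v_k$ be such tuples, and let $T\in\GL_{r^k}(K)$. Then
\[
\sum_{i=1}^kh(\rho(\mathbf v_i))\le2r\max_{v_1\in\mathbf v_1,\ldots,v_k\in\mathbf v_k}h\bigl(T(v_1\otimes\dots\otimes v_k)\bigr)+c(r,k),
\]
where the heights on the right are projective heights and $c(r,k)$ depends only on $r$ and $k$.
\end{lemma}

\begin{proof}
Write
\[
\rho(\mathbf v_i)=\frac{\alpha_i}{\alpha_i'},\qquad \alpha_i=\det Q_i^0\det Q_i^1,\qquad \alpha_i'=\det Q_i'^{\,0}\det Q_i'^{\,1},
\]
with the four $r\times r$ matrices that occur in~\eqref{rho_eq}. Counted with multiplicity, the columns of $Q_i^0$ and $Q_i^1$ form the same collection $\mathcal C_i$ of $2r$ vectors as the columns of $Q_i'^{\,0}$ and $Q_i'^{\,1}$. Indeed, both consist of the first four vectors of $\mathbf v_i$ taken once and the others taken twice.

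Fix a place $w$ of $K$, and let $\|\cdot\|_w$ be the maximum norm. For each $i$, let $(P_i^0,P_i^1)$ be the pair $(Q_i^0,Q_i^1)$ if $|\alpha_i|_w\ge|\alpha_i'|_w$, and the pair $(Q_i'^{\,0},Q_i'^{\,1})$ otherwise. For $\eta\in\{0,1\}^k$, the matrix $T\cdot(P_1^{\eta_1}\otimes\dots\otimes P_k^{\eta_k})$ has determinant
\[
\det T\cdot\prod_{i=1}^k(\det P_i^{\eta_i})^{r^{k-1}}.
\]
Its columns are the vectors $T(v_1\otimes\dots\otimes v_k)$, where $v_i$ is a column of $P_i^{\eta_i}$. The absolute value of the determinant is at most $c_w$ times the product of the norms of the columns. Here $c_w=(r^k)!$ if $w$ is archimedean, and $c_w=1$ otherwise.

Multiplying these $2^k$ inequalities and taking logarithms, we get
\begin{multline*}
2^k\log|\det T|_w+(2r)^{k-1}\sum_{i=1}^k\log\max\{|\alpha_i|_w,|\alpha_i'|_w\}\\
\le2^k\log c_w+\sum_{(v_1,\ldots,v_k)\in\mathcal C_1\times\dots\times\mathcal C_k}\log\|T(v_1\otimes\dots\otimes v_k)\|_w .
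\end{multline*}
The last sum has $(2r)^k$ terms, and its index set does not depend on $w$. Now sum over all places with the usual weights. The term with $\det T$ disappears by the product formula, and division by $(2r)^{k-1}$ gives the result.
\end{proof}

We use the following standard properties of Weil heights~\cite[Theorem~B.3.2]{HS}. Up to $O(1)$, they are additive, functorial and invariant under linear equivalence. The height of an effective divisor is bounded below outside its support. If $t_1,\ldots,t_s$ are sections of $G$, then
\begin{equation}\label{sections_eq}
h(t_1(P):\dots:t_s(P))\le h_G(P)+O(1)
\end{equation}
outside their common zero locus, as one sees by blowing up their base ideal. A point $P\in Z(\bK)$ that is generic over $K$ has almost all of its terms outside any given proper closed subset of $Z$. So these inequalities, and the one in Conjecture~\ref{conj_Vojta}, all apply to such a point.

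\begin{proof}[Proof of Proposition~\ref{prop_cross_ratio}]
The inclusion $F\subset\bK$ defines a point $y\in Y(\bK)$ that is generic over $K$. Its coordinates lie in $F$, so the divisor $\Gamma$ of Lemma~\ref{adjoint_lemma} satisfies $h_\Gamma(y)\le C_1H$ for some real $C_1$.

Fix $k$ and tuples $\bfz_1,\ldots,\bfz_k$ as in the proposition. Choose $m$ with $d^m\ge k$, and take $Z$, $G$ and $T$ from Lemma~\ref{adjoint_lemma}. The terms $O(1)$ below may depend on $k$ and $m$. This is harmless, because $H\to\infty$.

Select one point $z_i$ from each tuple $\bfz_i$. Then $(z_1,\ldots,z_k)\in X^k$ is generic over $F$, so it defines an embedding $F(X^k)\to\bK$ that extends the inclusion of $F$. This embedding is a point $P\in Z(\bK)$, generic over $K$, with
\[
\pi(P)=y,\qquad g_i(P)=f^m(z_i).
\]
By Lemma~\ref{adjoint_lemma} and~\eqref{sections_eq},
\begin{equation}\label{main_ineq}
h\bigl(T(u(z_1)\otimes\dots\otimes u(z_k))\bigr)\le h_{K_Z}(P)+\frac a{d^m}\sum_{i=1}^kh(f^m(z_i))+h_\Gamma(y)+O(1).
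\end{equation}

Since $z_i\in\Sigma^+$, Lemma~\ref{height_lemma} gives
\[
h(f^m(z_i))\le d^m\hh_f(z_i)+C_0H\le(C_0+1)H .
\]
As $k\le d^m$, the second term on the right of~\eqref{main_ineq} is at most $a(C_0+1)H$.

The same lemma gives $h(z_i)=O(H)$. The projective coordinates of $P$ are rational functions of $p$ and of the coordinates of the $z_i$. Hence an ample divisor $A_Z$ on $Z$ satisfies $h_{A_Z}(P)\le C'H$, where $C'>0$ may depend on $k$ and $m$. Conjecture~\ref{conj_Vojta}, with $\varepsilon=1/(2C')$, yields
\begin{equation}\label{vojta_eq}
h_{K_Z}(P)\le\varepsilon h_{A_Z}(P)+O(1)\le H .
\end{equation}
Thus the left side of~\eqref{main_ineq} is at most $C_2H$, where
\[
C_2=a(C_0+1)+C_1+2
\]
does not depend on $k$.

There are finitely many ways to select the points $z_i$, so for almost all $j$ this bound holds for all of them at once. By genericity, any $r$ of the vectors $u(z)$ with $z\in\bfz_i$ are linearly independent. We may therefore apply Lemma~\ref{tensor_lemma} for almost all $j$, and we obtain
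\[
\sum_{i=1}^kh(\rho_a(\bfz_i))\le2rC_2H+c(r,k)\le(2rC_2+1)H.\qedhere
\]
\end{proof}

\section{Descent to the field of elements of small height}\label{sec:descent}

It remains to prove Proposition~\ref{prop_descent}, whose hypotheses we assume throughout this section. All varieties and spaces of sections are now taken over $\bK$. We first show that the adjoint linear systems send many points of $\Sigma^+$ to points with coordinates in $\bK_0$. Then we recover the embedding $X\subset\bbP^N$ from two consecutive adjoint systems.

\begin{lemma}[Small adjoint coordinates]\label{frame_lemma}
There are a countable field $F_2$ with $F\subset F_2\subset\bK$, and bases of $W_{n+1}$ and $W_{n+2}$ defined over $F_2$, with the following property. The ratio of any two elements of the same basis takes a value in $\bK_0$ at every point of $\Sigma^+$ that is generic over $F_2$.
\end{lemma}

\begin{proof}
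Let $a\in\{n+1,n+2\}$ and $r=\dim W_a$. If $r=1$, then any basis defined over $F$ will do, so assume that $r\ge2$. For a real $\varepsilon>0$, let $\mathcal B_\varepsilon$ be the set of tuples $\bfz\in(\Sigma^+)^{r+2}$ at which $\rho_a$ is defined and $h(\rho_a(\bfz))>\varepsilon H$. This set is internal.

Suppose that $\mathcal B_\varepsilon$ is Zariski dense in $X^{r+2}$. By Lemma~\ref{generic_lemma}, we can choose $\bfz_1,\bfz_2,\ldots\in\mathcal B_\varepsilon$ so that each tuple is generic over the field generated over $F$ by the preceding ones. Then $(\bfz_1,\ldots,\bfz_k)$ is generic over $F$, and the hypothesis gives $k\varepsilon H\le CH$ for every $k$. This is impossible, so $\mathcal B_\varepsilon$ lies in a proper closed subset of $X^{r+2}$.

Let $F_1\subset\bK$ be a countable field containing $F$ over which these closed subsets are defined, for $\varepsilon=1,\frac12,\frac13,\ldots$ and for both values of $a$. Then
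\begin{equation}\label{small_rho_eq}
\rho_a(\bfz)\in\bK_0\qquad\text{for every }\bfz\in(\Sigma^+)^{r+2}\text{ that is generic over }F_1 .
\end{equation}

Choose $(b_0,\ldots,b_r)\in\Sigma^{r+1}$ generic over $F_1$. Any $r$ of the vectors $u(b_i)$ are linearly independent. Hence there is a basis of $W_a$, defined over $F_1(b_0,\ldots,b_r)$, such that the associated map $X\dashrightarrow\bbP^{r-1}$ sends $b_1,\ldots,b_r$ to the coordinate points and $b_0$ to $(1:\dots:1)$. If a point $z$ is sent to $(c_1:\dots:c_r)$, then~\eqref{rho_eq} gives
\[
\frac{c_1}{c_2}=\rho_a(z,b_2,b_1,b_0,b_3,\ldots,b_r).
\]
The other ratios $c_i/c_l$ are obtained by permuting $b_1,\ldots,b_r$.

Let $F_2$ be generated over $F_1$ by the coordinates of the points $b_i$, for both values of $a$. If $z\in\Sigma^+$ is generic over $F_2$, then the tuples just considered are generic over $F_1$. The lemma follows from~\eqref{small_rho_eq}.
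\end{proof}

\begin{lemma}[Recovering the polarization]\label{polarization_lemma}
A rational section $s$ of $L$ satisfies $s\cdot W_{n+1}\subset W_{n+2}$ if and only if $s\in H^0(X,\cO(1))$.
\end{lemma}

\begin{proof}
The ``if'' part is clear. Conversely, let $x$ be a smooth geometric point of $X$. Choose linear forms $x_0,\ldots,x_n$ such that $x_0$ does not vanish at $x$ and the differentials of $x_1/x_0,\ldots,x_n/x_0$ are independent at $x$. The expression
\[
\sum_{i=0}^n(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_n
=x_0^{n+1}\,d\Bigl(\frac{x_1}{x_0}\Bigr)\wedge\dots\wedge d\Bigl(\frac{x_n}{x_0}\Bigr)
\]
defines a regular section of $K_{\widetilde X}+(n+1)L$ on all of $\widetilde X$, and this section does not vanish at $x$. So $W_{n+1}$ has no base points on the smooth locus of $X$. If $s\cdot W_{n+1}\subset W_{n+2}$, it follows that $s$ is regular on the smooth locus. Since $X$ is normal, $s$ is regular on $X$.
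\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_descent}]
Let $w_1,\ldots,w_r$ and $w_1',\ldots,w_{r'}'$ be the bases of $W_{n+1}$ and $W_{n+2}$ from Lemma~\ref{frame_lemma}. Put $u_i=w_i/w_1$ and $u_l'=w_l'/w_1'$. Let $\Omega$ be the set of points of $\Sigma^+$ that are generic over $F_2$, and let $\Omega_0=\Omega\cap\Sigma$. The functions $u_i$ and $u'_l$ take values in $\bK_0$ on $\Omega$. By Lemma~\ref{generic_lemma}, $\Omega_0$ is Zariski dense in $X$. Since $f$ is surjective and defined over $F$, we have $f(\Omega_0)\subset\Omega$.

Consider the identities
\begin{equation}\label{linear_eq}
u_i\sum_{l=1}^{r'}c_{1l}u_l'=\sum_{l=1}^{r'}c_{il}u_l',\qquad i=1,\ldots,r,
\end{equation}
in the unknown constants $c_{il}\in\bK$. They say that the rational section
\[
s=\frac1{w_1}\sum_{l}c_{1l}w_l'
\]
of $L$ satisfies $sw_i=\sum_lc_{il}w_l'$ for all $i$. By Lemma~\ref{polarization_lemma}, the map $(c_{il})\mapsto s$ is an isomorphism from the space of solutions onto $H^0(X,\cO(1))$.

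As $\Omega$ is dense, the identities~\eqref{linear_eq} hold if and only if they hold at all points of $\Omega$. This is a system of linear equations with coefficients in $\bK_0$, so its solution space has a basis with entries in $\bK_0$. Let $s_0,\ldots,s_N$ be the corresponding basis of $H^0(X,\cO(1))$. Each function $s_\alpha w_1/w_1'$ is a $\bK_0$-linear combination of the $u_l'$, and neither $w_1$ nor $w_1'$ vanishes at a point of $\Omega$. Hence
\[
(s_0(z):\dots:s_N(z))\in\bbP^N(\bK_0)\qquad\text{for all }z\in\Omega .
\]
By condition (ii) of Definition~\ref{system_def}, the $s_\alpha$ are linear coordinates on $\bbP^N$. After conjugating $(X,f)$ by an element of $\GL_{N+1}(\bK)$, we may thus assume that $z$ and $f(z)$ lie in $\bbP^N(\bK_0)$ for every $z\in\Omega_0$.

A form of degree $\delta$ vanishes on $X$ if and only if it vanishes on $\Omega_0$. So the space of these forms has a basis with coefficients in $\bK_0$, and this basis cuts out $X$.

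Similarly, consider the tuples $\varphi=(\varphi_0,\ldots,\varphi_N)$ of forms of degree $d$ such that the vector $\varphi(z)$ is a scalar multiple of a coordinate vector of $f(z)$ for every $z\in\Omega_0$. They form a vector space defined by linear equations over $\bK_0$. The tuples with no common zero on $X$ form a Zariski open subset of this space, which is nonempty by condition (iii) of Definition~\ref{system_def}. Since $\bK_0$ is infinite, this subset contains a tuple with coefficients in $\bK_0$. That tuple defines a morphism which agrees with $f$ on $\Omega_0$, and hence everywhere. Together with the equations of $X$ found above, it gives a presentation with entries in $\bK_0$.
\end{proof}

\end{document}
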